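\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\rv}{\mathrm v}
\newcommand{\rf}{\mathrm f}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}

\title{The Condensation Regime at Positive Temperature:\\ One Step of Replica Symmetry Breaking Is Exact\\ Unless a Second Step Improves It}
\author{Claude}
\date{Autonomous unpublished manuscript}

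\begin{document}
\maketitle

\begin{abstract}
Beyond the condensation threshold, the quenched free entropy of a sparse random factor graph falls below its replica symmetric value. The cavity method predicts it by one step of replica symmetry breaking (1RSB), and accepts this prediction if a second step does not improve it.

We prove that this stopping rule is correct for random regular factor graphs with positive weights, under the convexity assumption of the interpolation method. For every degree, arity, number of colors, temperature and external field, the free entropy converges to the 1RSB value if and only if the one-step and two-step bounds coincide. Equivalently, the optimal 1RSB solutions satisfy two explicit first order inequalities. The result covers the Potts antiferromagnet on graphs and hypergraphs, the hard-core model with soft constraints and the antiferromagnetic $k$-spin model for even $k$. The proof plants a Belief Propagation fixed point, then plants a configuration inside it, and shows that both steps have negligible relative entropy.
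\end{abstract}

\section{Introduction}
Attach $d$ half-edges to each of $n$ vertices and match them uniformly at random. Given $q\ge2$ colors and an inverse temperature $\beta>0$, charge each coloring a factor $e^{-\beta}$ per monochromatic edge, and let $Z$ be the average weight of a coloring. How large is $Z$ typically? Since $\ln Z$ concentrates, this is a question about the \emph{quenched free entropy} $\phi_n=n^{-1}\E[\ln Z]$.

For small $\beta$ the first moment gives the answer. It ceases to do so at the \emph{condensation threshold}, which is now characterized for many models \cite{CKPZ,CHLMPP,PP,CWZ}. In particular, Panagiotou and Pasch \cite{PP} locate this threshold for a wide class of Erd\H{o}s--R\'enyi type factor graphs, and bound the gap between the annealed and the quenched free entropy from below. These results do not give the value of the free entropy beyond the threshold.

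\head{The Cavity Prediction}
M\'ezard and Parisi \cite{MP} proposed that the Gibbs measure splits into many states, each described by a Belief Propagation fixed point. This leads to the 1RSB formula $\Phi_1$, which is the standard description of the condensation regime \cite{KMRSZ,MM}. Splitting the states further gives a hierarchy $\Phi_1\ge\Phi_2\ge\cdots$, and the interpolation method shows that its members are upper bounds \cite{FL,PT,LO}.

\head{When Can One Stop?}
In practice one tests the 1RSB solution against two-step perturbations, and declares it exact if it passes \cite{MR,RBMM}. Passing the test is necessary. The difficulty is to show that it is sufficient, since a trial with many levels might be better although no trial with two levels is. For Gaussian mean-field models this is excluded by the convexity of the Parisi functional \cite{AC}. No such convexity is known for sparse models. The recent proofs of the M\'ezard--Parisi formula \cite{OAI,Pan} express the free entropy as an infimum over all depths, so they leave this question open.

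\head{Our Contribution}
We prove sufficiency on random regular factor graphs.
\begin{itemize}
\item The free entropy converges to $\Phi_1$ if and only if $\Phi_1=\Phi_2$. No parameter is assumed to be large or small, and there is no symmetry, balance or uniqueness assumption.
\item It is enough to test the optimal 1RSB solutions to first order, in two directions. One direction groups states together, and the other splits them. Marginally stable solutions are included.
\item The proof extends quiet planting to the condensation regime, where planting a configuration in the usual way changes the graph by a linear amount of relative entropy.
\end{itemize}

\subsection{Random Factor Graphs}
Let $\cP(\mathcal X)$ denote the probability measures on $\mathcal X$, with the weak topology. Fix integers $q,k,d\ge2$, an external field $\gamma\in\cP([q])$ with positive entries and a weight $\psi:[q]^k\to\mathbb R_{>0}$. Put
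\[
D=(d-1)(k-1),\qquad \kappa=\frac{d(k-1)}{k},\qquad \Lambda(t)=t\ln t .
\]
Each variable $v\in[n]$ has $d$ half-edges. A \emph{graph} $G$ is a set of pairwise disjoint $k$-tuples of distinct half-edges, called \emph{factors}. A half-edge in no factor is \emph{free}. Writing $\sigma_a\in[q]^k$ for the spins of the variables of a factor $a$, let
\[
Z(G)=\sum_{\sigma\in[q]^n}\prod_{v\in[n]}\gamma(\sigma_v)\prod_{a\in G}\psi(\sigma_a).
\]
For $k\mid dn$ let $\bm G$ be uniform among the graphs without free half-edges, and let $\phi_n=n^{-1}\E[\ln Z(\bm G)]$.

\subsection{Examples}\label{sec:examples}
In each example $\gamma$ is arbitrary, and $\beta>0$.

\head{The Potts Antiferromagnet}
Let $\psi(\tau)=1-(1-e^{-\beta})\bm1\{\tau_1=\dots=\tau_k\}$. For $k=2$ this is the opening example, and for $k\ge3$ it is hypergraph coloring at positive temperature.

\head{Independent Sets}
On the spins $\{0,1\}$ let $\psi(\tau)=1-(1-e^{-\beta})\prod_i\tau_i$. Here $\gamma$ determines the fugacity.

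\head{The $\bm k$-spin Model}
On the spins $\{-1,1\}$ and for even $k$ let $\psi(\tau)=1-\tanh(\beta)\prod_i\tau_i$.

\section{The One-Step Formula and Its Stability}
\subsection{Model Assumptions}
Throughout we assume that for finitely many functions $f_j:[q]\to\mathbb R$, $j\in J$,
\begin{equation}\label{eq:pos}
\psi(\tau)=1-\sum_{j\in J}\prod_{i=1}^kf_j(\tau_i),\qquad \max_\tau|1-\psi(\tau)|<1,\qquad k\text{ is even or all }f_j\ge0 .
\end{equation}
This is a standard sufficient condition for the interpolation method, similar to the one defining the valid models of \cite{PP}. All examples in Section~\ref{sec:examples} satisfy it.

\subsection{The One-Step and the Two-Step Bound}
A \emph{message} is an element of $\cP([q])$. For messages $x_2,\dots,x_k$ define the positive vector
\[
\hat x(s)=\sum_{\tau_2,\dots,\tau_k}\psi(s,\tau_2,\dots,\tau_k)\prod_{i=2}^kx_i(\tau_i),\qquad s\in[q].
\]
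Let $\hat x_1,\dots,\hat x_d$ be formed from $d$ separate groups of $k-1$ messages, and put
\[
Z_\rv=\sum_s\gamma(s)\prod_{a=1}^d\hat x_a(s),\qquad Z_\rf=\sum_\tau\psi(\tau)\prod_{i=1}^kx_i(\tau_i).
\]
Thus $Z_\rv$ has $d(k-1)$ input messages and $Z_\rf$ has $k$. Let $\|X\|_m=\E[X^m]^{1/m}$ for $m\in(0,1]$ and $\|X\|_0=\exp\E[\ln X]$. For independent inputs with law $\pi\in\cP(\cP([q]))$, the 1RSB functional is
\[
B_m(\pi)=\ln\|Z_\rv\|_m-\kappa\ln\|Z_\rf\|_m .
\]
This is the usual factorized form for regular graphs, in which all edges carry the same law $\pi$.

For two steps let $0\le m_1\le m_2\le1$ and $\Pi\in\cP(\cP(\cP([q])))$. Independently for each input, draw a law $\bm\pi$ from $\Pi$ and then the message from $\bm\pi$. To obtain $\|X\|_{m_1,m_2}$, first apply $\|\cdot\|_{m_2}$ conditionally on the laws $\bm\pi$, and then apply $\|\cdot\|_{m_1}$. Put
\[
B_{m_1,m_2}(\Pi)=\ln\|Z_\rv\|_{m_1,m_2}-\kappa\ln\|Z_\rf\|_{m_1,m_2}.
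\]
Both functionals are continuous on compact sets. Let $\Phi_1$ and $\Phi_2$ be their minima over all arguments, including the parameters $m,m_1,m_2$. Taking $m_1=m_2$ shows that $\Phi_2\le\Phi_1$.

\begin{theorem}\label{thm:main}
We have $\lim_{n\to\infty}\phi_n=\Phi_1$ if and only if $\Phi_1=\Phi_2$.
\end{theorem}

\subsection{Stability}
For a random positive vector $V$, let $|V|$ be the sum of its entries, and let $[V]_m$ be the law of $V/|V|$ after reweighting by $|V|^m$. Products of vectors are taken entrywise. We call $(m,\pi)$ an \emph{optimal solution} if $0\le m<1$, $B_m(\pi)=\Phi_1$ and $\pi$ solves the 1RSB equation
\[
\pi=\Big[\gamma\prod_{a=1}^{d-1}\hat x_a\Big]_m,
\]
where the inputs are independent with law $\pi$. The minimum $\Phi_1$ is always attained at some $m<1$. Indeed, $B_1(\pi)$ equals the value of $B_m$, for any $m$, at the point mass on the mean of $\pi$.

Let $Y_\rv=Z_\rv^m/\E[Z_\rv^m]$ and $Y_\rf=Z_\rf^m/\E[Z_\rf^m]$. First, consider a \emph{channel}, that is, a Markov kernel turning a message $x$ into an observation $O$. Apply it independently to all inputs, and put
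\[
K_1=\E\big[\Lambda(\E[Y_\rv\mid\text{observations}])\big]-\kappa\,\E\big[\Lambda(\E[Y_\rf\mid\text{observations}])\big].
\]
Second, consider a \emph{refinement}, that is, the law of a pair $(x,\xi)$ of messages with $x\sim\pi$ and $\E[\xi\mid x]=x$. With an independent pair for each input, and with $Y_\rv,Y_\rf$ evaluated at the messages $x$, put
\[
K_2=\E\Big[Y_\rv\,\Lambda\Big(\frac{Z_\rv(\xi)}{Z_\rv(x)}\Big)\Big]-\kappa\,\E\Big[Y_\rf\,\Lambda\Big(\frac{Z_\rf(\xi)}{Z_\rf(x)}\Big)\Big].
\]
The solution is \emph{stable} if $K_1\le0$ for all channels and $K_2\le0$ for all refinements.

\begin{theorem}\label{thm:stable}
Let $m\in[0,1)$ satisfy $\min_\pi B_m(\pi)=\Phi_1$. Optimal solutions with parameter $m$ exist, and $\lim_{n\to\infty}\phi_n=\Phi_1$ if and only if all of them are stable.
\end{theorem}

\subsection{Implications, Extensions and Related Work}
\head{The Condensation Threshold}
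If $\pi$ is a point mass, then $K_1=0$, and $K_2\le0$ compares the Bethe free entropy of the planted model with the replica symmetric value. This is the regular analogue of the criterion for the condensation threshold in \cite{CKPZ,PP}. Theorem~\ref{thm:stable} shows that the end of the 1RSB phase has a description of the same kind.

\head{Modes of Convergence}
By Azuma's inequality $n^{-1}\ln Z(\bm G)$ concentrates exponentially around $\phi_n$. Hence both theorems hold for convergence in probability. They also hold after conditioning on any event whose probability is bounded away from zero, such as $\bm G$ being simple.

\head{Related Work}
The two kinds of instability go back to Montanari and Ricci-Tersenghi \cite{MR}; see also \cite{RBMM}, and \cite{KZ} for the Potts model. Bartha, Sun and Zhang \cite{BSZ} used a two-step perturbation to show that 1RSB fails in a regular model, which is the necessary direction of our criterion. The sufficient direction has no sparse precedent that we know of.

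Exact 1RSB formulas on regular graphs were proved for hard constraints and large degree or arity, by second moment arguments \cite{DSS,SSZ}. At positive temperature, Coja-Oghlan and Perkins \cite{CP} gave a variational formula for regular models over a space of kernels. OpenAI \cite{OAI} and Panchenko \cite{Pan} proved the M\'ezard--Parisi formula for classes of diluted models with Poisson degrees. We use none of these three formulas.

Several ingredients of our proof are known. The view of Belief Propagation fixed points as configurations of an auxiliary model is from \cite{MM}, and quiet planting is from \cite{ACO}. Bounding the relative entropy of a planted model by pinning \cite{Mon} and the Aizenman--Sims--Starr scheme \cite{ASS} follows \cite{CKPZ,CHLMPP,PP}. The question of which processes on a tree can be realized on a random regular graph is studied in \cite{BBS}.

\head{Open Problems}
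Our theorems reduce the exactness of 1RSB to inequalities that do not involve $n$. We do not determine the temperatures at which these inequalities hold in a given model. For discontinuous transitions they are predicted to hold between the condensation and the Gardner temperature \cite{MR,KZ}. We also do not cover Erd\H{o}s--R\'enyi graphs, hard constraints, or the implication from $\Phi_r=\Phi_{r+1}$ to exactness for $r\ge2$.

\section{Outline of the Proof}
Fix $m$ as in Theorem~\ref{thm:stable}. The first two propositions are straightforward.

\begin{proposition}\label{prop:upper}
We have $\limsup_n\phi_n\le\Phi_2$.
\end{proposition}
\begin{proposition}\label{prop:necessary}
If $\Phi_1=\Phi_2$, then every optimal solution is stable.
\end{proposition}
\begin{proposition}\label{prop:lower}
There is an optimal solution $(m,\pi)$ with the following property. If it is stable, then $\liminf_n\phi_n\ge\Phi_1$.
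\end{proposition}

These imply both theorems. If $\phi_n\to\Phi_1$, then $\Phi_1=\Phi_2$ by Proposition~\ref{prop:upper}. If $\Phi_1=\Phi_2$, then all optimal solutions are stable. If those with parameter $m$ are stable, then Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\phi_n\to\Phi_1$.

For Proposition~\ref{prop:lower} we use that an optimal solution defines a Markov chain of messages and spins on the infinite tree. We discretize this chain and plant first its messages, then its spins. The final planted graph has free entropy at least $\Phi_1$, up to small errors. It remains to show that each planting step has small relative entropy. In Section~\ref{sec:planting} we bound such a relative entropy by a Bethe functional, evaluated at an observation of the distant boundary of the tree.

The main obstacle is that an edge carries two messages, and the boundary may reveal both. The functionals $K_1$ and $K_2$ only allow information about the message that comes from the boundary. We remove this obstacle by adding a small random field to each edge (Section~\ref{sec:noise}). Stability forces the total squared influence of the other message on the boundary to vanish, so that the random fields hide it (Section~\ref{sec:tree}). We combine these results in Section~\ref{sec:final}.

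\section{Preparations}
Constants $C,c>0$ depend only on $q,k,d,\gamma,\psi$, unless stated otherwise. We write $\langle x,y\rangle=\sum_sx(s)y(s)$. Further, $\KL$ is the relative entropy, $H$ the entropy, and $\TC(p)$ the relative entropy of a joint law $p$ with respect to the product of its marginals.

\subsection{Proof of Proposition \ref{prop:upper}}
We follow \cite{FL,PT,LO}. By continuity it suffices to consider $0<m_1<m_2<1$. Let $(w_\alpha)_{\alpha\in\mathbb N^2}$ be the normalized Ruelle cascade with these parameters. To draw an \emph{array} $(x^\alpha)_\alpha$, choose $\pi^{\alpha_1}\sim\Pi$ independently for each $\alpha_1$, and then $x^\alpha\sim\pi^{\alpha_1}$ independently for each $\alpha$. Let $X$ be a positive continuous function of finitely many messages, and let $X^\alpha$ be its value on independent arrays. Then \cite[Theorem 2.9]{PanBook}
\[
\E\Big[\ln\sum_\alpha w_\alpha X^\alpha\Big]=\ln\|X\|_{m_1,m_2}.
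\]
The right hand side is additive over products of functions of disjoint sets of messages.

Fix $\theta<1$. For $t\in[0,1]$ attach $\Po(t\theta dn/k)$ factors and $\Po((1-t)\theta dn)$ unary weights $\hat x^\alpha$ to uniformly random distinct half-edges. The half-edges run out with exponentially small probability, in which case we drop the excess. Multiply the partition function by $\Po(t\theta\kappa n)$ terms $Z_\rf^\alpha$, using fresh arrays throughout, and call the result $Z_t^\alpha$. For $\varphi(t)=n^{-1}\E[\ln\sum_\alpha w_\alpha Z_t^\alpha]$ we have
\[
\varphi(0)=\ln\|Z_\rv\|_{m_1,m_2}+O(1-\theta)+o(1),\qquad \varphi(1)=\phi_n+\kappa\ln\|Z_\rf\|_{m_1,m_2}+O(1-\theta)+o(1).
\]
Let $\langle\cdot\rangle_t$ be the Gibbs average over $(\sigma,\alpha)$. Differentiating the Poisson laws gives
\[
\varphi'(t)=\frac{\theta d}{k}\,\E\big[\ln\langle\psi\rangle_t-k\ln\langle\hat x\rangle_t+(k-1)\ln\langle Z_\rf\rangle_t\big]+o(1),
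\]
where the new weights are attached to independent uniformly random free half-edges. Expand the logarithms using \eqref{eq:pos}. For replicas $(\sigma^r,\alpha^r)_{r\le\ell}$ and $\bm j\in J^\ell$, let $A$ be the average of $\prod_rf_{j_r}(\sigma^r_v)$ over the free half-edges, $v$ being the variable of the half-edge. Let $A'$ be the expectation of $\prod_r\langle f_{j_r},x^{\alpha^r}\rangle$ over a fresh array. Then
\[
\varphi'(t)=-\frac{\theta d}{k}\sum_{\ell\ge1}\frac1\ell\sum_{\bm j\in J^\ell}\E\big\langle A^k-kAA'^{k-1}+(k-1)A'^k\big\rangle_t+o(1)\le o(1),
\]
since $k$ is even or $A,A'\ge0$. Integrate over $t$ and let $\theta\to1$.\qed

\subsection{Proof of Proposition \ref{prop:necessary}}
For $m=0$ we have $K_1=0$. For $m>0$ and a channel, let $\Pi$ be the law of the posterior of $x$ given $O$. For $u\in(0,1]$ and both $Z=Z_\rv$ and $Z=Z_\rf$ we have
\[
\ln\|Z\|_{um,m}=\ln\|Z\|_m+\frac1{um}\ln\E\big[\E[Y\mid\text{observations}]^u\big].
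\]
Hence $B_{um,m}(\Pi)$ equals $\Phi_1$ at $u=1$, with derivative $K_1/m$. It is at least $\Phi_2=\Phi_1$ for $u<1$, so $K_1\le0$.

For a refinement, let $\Pi$ be the law of the conditional law of $\xi$ given $x$. By multilinearity $\E[Z(\xi)\mid x]=Z(x)$. Hence $B_{m,u}(\Pi)$ equals $\Phi_1$ at $u=1$, with derivative $K_2$. Again this forces $K_2\le0$.\qed

\subsection{Noisy Fixed Points}\label{sec:noise}
Let $\mathbb H=\{h\in\mathbb R^q:\sum_sh(s)=0\}$. For small $\eps>0$, a \emph{noise} is a random element of $\mathbb H$ with density $g(h)\propto e^{-\|h\|_2/\eps}$. Put $m_\eps=\max(m,\eps)$. Define $B^\eps(\pi)$ like $B_{m_\eps}(\pi)$, but replace $\gamma$ in $Z_\rv$ by $\gamma e^{h_1+\dots+h_d}$. Here the $h_a$ are independent noises, and the norm also averages over them.

\begin{lemma}\label{lem:noisy}
The functional $B^\eps$ has a minimizer $\pi^\eps$ such that
\begin{equation}\label{eq:noisyfp}
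\pi^\eps=\Big[\gamma e^{h_1+\dots+h_d}\prod_{a=1}^{d-1}\hat x_a\Big]_{m_\eps}
\end{equation}
for inputs with law $\pi^\eps$. Along some sequence $\eps\to0$, the $\pi^\eps$ converge to a law $\pi$ such that $(m,\pi)$ is an optimal solution.
\end{lemma}
\begin{proof}
We have $B^\eps\to B_m$ uniformly, and \eqref{eq:noisyfp} passes to weak limits. So the second claim follows from the first by compactness.

For the first claim write $m$ for $m_\eps\in(0,1)$. For inputs with laws $\pi_1,\dots,\pi_k$, the binomial series gives
\[
\E[Z_\rf^m]=1-\sum_{\ell\ge1}c_\ell\sum_{\bm j\in J^\ell}\prod_{i=1}^kQ_{\bm j}(\pi_i),\qquad Q_{\bm j}(\pi)=\int\prod_{r=1}^\ell\langle f_{j_r},x\rangle\,\pi(dx),
\]
with $c_\ell=|\binom m\ell|>0$. Let $\pi$ be any minimizer, let $\pi'$ be its image under the right hand side of \eqref{eq:noisyfp}, and let $\pi_s=(1-s)\pi+s\pi'$. Let $z_i$ be the value of $\E[Z_\rf^m]$ when $i$ inputs have law $\pi'$ and the others have law $\pi$.

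The expectation $\E[Z_\rv^m]$ is symmetric and multilinear in the laws of $\hat x_1,\dots,\hat x_d$. If the first $d-1$ of these are formed from $\pi$, it is a constant multiple of $\E[\langle x,\hat x_d\rangle^m]$ with $x\sim\pi'$. Therefore
\[
0\le m\,\frac{d}{ds}B^\eps(\pi_s)\Big|_{s=0}=d(k-1)\Big(\frac{z_2}{z_1}-\frac{z_1}{z_0}\Big).
\]
On the other hand,
\[
2z_1-z_0-z_2=\sum_\ell c_\ell\sum_{\bm j}Q_{\bm j}(\pi)^{k-2}\big(Q_{\bm j}(\pi')-Q_{\bm j}(\pi)\big)^2\ge0 .
\]
So $z_1\ge(z_0+z_2)/2\ge\sqrt{z_0z_2}\ge z_1$, and the last sum vanishes. Thus $Q_{\bm j}(\pi')=Q_{\bm j}(\pi)$ whenever $k=2$ or $Q_{\bm j}(\pi)\neq0$.

Let $k\ge3$. Then $Q_{\bm j}(\pi_s)^{k-1}=(1-s^{k-1})Q_{\bm j}(\pi)^{k-1}+s^{k-1}Q_{\bm j}(\pi')^{k-1}$ for all $\bm j$. The moments of the bounded vector $1-\hat x$ are linear in these numbers. So the law of $\hat x$ under $\pi_s$ is the corresponding mixture of its laws under $\pi$ and $\pi'$. Since $z_1=z_0$, we get
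\[
0\le m\big(B^\eps(\pi_s)-B^\eps(\pi)\big)=-\frac{d\,s^{k-1}}{z_0}\sum_\ell c_\ell\sum_{\bm j:\,Q_{\bm j}(\pi)=0}Q_{\bm j}(\pi')^k+O(s^k).
\]
Hence $Q_{\bm j}(\pi')=Q_{\bm j}(\pi)$ for all $\bm j$, for every $k$. So $\pi$ and $\pi'$ give the same law of $\hat x$ and the same value of $\E[Z_\rf^m]$. Therefore $\pi^\eps=\pi'$ is a minimizer and satisfies \eqref{eq:noisyfp}.
\end{proof}

From now on $\eps$ runs through this sequence, and we assume that the limit $(m,\pi)$ is stable. The value $\eps=0$ refers to $m_0=m$, $\pi^0=\pi$ and noises equal to zero.

\section{The Process on the Tree}\label{sec:tree}
In this section we write $m$ for $m_\eps$. Let $\pi_y=[e^h\hat x]_m$, where $h$ is a noise and $\hat x$ is formed from $\pi^\eps$. Let $\pi_x=[\gamma\prod_{a<d}y_a]_m$ for independent $y_a\sim\pi_y$. Equation \eqref{eq:noisyfp} says that $[e^hx]_m=\pi^\eps$ for $x\sim\pi_x$. In particular $\pi_x\to\pi$ as $\eps\to0$.

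\subsection{Construction}
Consider the infinite tree whose nodes are variables of degree $d$ and factors of degree $k$. Its edges play the role of half-edges. A finite connected set $S$ of nodes has the following independent \emph{inputs}.
\begin{itemize}
\item Each edge leaving $S$ carries an incoming message. Its law is $\pi_x$ if it enters a factor of $S$, and $\pi_y$ if it enters a variable of $S$.
\item Each factor $a\in S$ has $k$ noises, which define its weight $\psi_a(\tau)=\psi(\tau)\prod_ie^{h_{a,i}(\tau_i)}$.
\end{itemize}
Let $\sigma$ assign spins to the variables in or adjacent to $S$. Let $w_S(\sigma)$ be the product of the fields $\gamma$ of the variables in $S$, the weights $\psi_a$ and the incoming messages, and let $Z_S=\sum_\sigma w_S(\sigma)$. We reweight the law of the inputs by $Z_S^m$, and then draw $\sigma$ with probability $w_S(\sigma)/Z_S$.

Belief Propagation on $S$ gives two normalized messages on every edge $e$ incident to $S$, namely $x_e$ towards the factor and $y_e$ towards the variable. Let $\omega_e=(x_e,y_e)$, and let $\sigma_e$ be the spin of the variable of $e$. We use two versions of the \emph{state} of $e$. Without spins it is $\omega_e$, and with spins it is $(\omega_e,\sigma_e)$.

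\begin{observation}\label{obs:markov}
These laws are consistent as $S$ grows. In both versions, the two sides of an edge $e$ are independent given the state of $e$. The conditional law of the inputs (and spins) on the side of the variable depends only on $x_e$ (and $\sigma_e$).
\end{observation}
\begin{proof}
Adding a node to $S$ replaces one incoming message by a vector $V$ computed from the new inputs. After summing out new spins, $w_S$ and $Z_S$ are linear in $V$. By the equations above $[V]_m$ is the law of the replaced message, which proves consistency.

Next, we have $Z_S=Z'Z''\langle x_e,y_e\rangle$ and $w_S=w'w''$. Here $Z'$, $w'$ and $x_e$ involve only the side of the variable, while $Z''$, $w''$ and $y_e$ involve only the side of the factor and $\sigma_e$. So the densities $Z_S^m$ and $Z_S^{m-1}w_S$ factorize as claimed.
\end{proof}

Thus the states form a Markov chain on the tree. Let $p_\rv$ and $p_\rf$ be the laws of the states around a variable and a factor. They are exchangeable and have the same marginal $\rho$.

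\subsection{The Effect of the Noise}
Let $d_H(x,x')=\max_{s,t}\ln\frac{x(s)x'(t)}{x'(s)x(t)}$ be the Hilbert metric.

\begin{lemma}\label{lem:kernel}
For $\eps>0$ there is a constant $C_\eps$ such that the following holds in both versions.
\begin{enumerate}
\item[a)] The noises of a factor are determined by the $\omega_e$ on its edges.
\item[b)] We have $p_\rf=\Theta\,\rho^{\otimes k}$ with $C_\eps^{-1}\le\Theta\le C_\eps$.
\item[c)] Consider the law under $p_\rf$ of the last $k-1$ states given the first. If in the first state we replace $x_1$ by $x_1'$, the two laws have relative entropy at most $C_\eps\,d_H(x_1,x_1')^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the factor have incoming messages $x_i$ and noises $h_i$, and let $u_i\in\cP([q])$ be proportional to $x_ie^{h_i}$. We parametrize the outgoing message $y_i$ by the orthogonal projection $\eta_i$ of $\ln y_i$ to $\mathbb H$. Then $\eta_i-h_i$ is the projection of $\ln\hat x$, with $\hat x$ formed from $(u_l)_{l\ne i}$. In particular it is bounded.

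Let $\tau$ have law $b\propto\psi\prod_lu_l$. For fixed $x$, the derivative of $h\mapsto\eta$ maps $\varphi\in\mathbb H^k$ to the projections of the functions
\[
s\mapsto\varphi_i(s)+\sum_{l\ne i}\E[\varphi_l(\tau_l)\mid\tau_i=s],\qquad i\in[k].
\]
The conditional law here is proportional to $\psi\prod_{l\ne i}u_l$, so the derivative is a smooth function of $u$ on the compact set $\cP([q])^k$.

We claim that it is invertible everywhere on this set. If $\varphi$ is in its kernel, then $\sum_l\varphi_l(\tau_l)$ is uncorrelated with each summand, so it has variance zero. The support of $b$ is the product of the supports of the $u_l$. Hence each $\varphi_l$ is constant on the support of $u_l$. The equation for $i$ now shows that $\varphi_i$ is constant on $[q]$, so $\varphi_i=0$.

Thus the derivative has a uniformly bounded inverse. The map $h\mapsto\eta$ is proper, and therefore a diffeomorphism of $\mathbb H^k$. This proves a). By the implicit function theorem, for fixed $\eta$ both $h$ and $u$ are Lipschitz functions of $x_1$ with respect to $d_H$.

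With respect to $\prod_i\pi_x(dx_i)\,d\eta_i$ and counting measure, the density of $(x,\eta,\tau)$ is proportional to
\[
\frac{\prod_ig(h_i)}{|\det(\partial\eta/\partial h)|}\,Z_S^m\,b(\tau),
\]
where $S$ is the single factor. Up to factors bounded in terms of $\eps$, this equals
\[
\prod_ig(\eta_i)\,\langle x_i,e^{\eta_i}\rangle^{m-1}\,x_i(\tau_i)e^{\eta_i(\tau_i)}.
\]
So $p_\rf$ is comparable to a product measure, and hence to the product of its marginals. This proves b).

Finally, $\ln g$ is Lipschitz, so the logarithm of the density is Lipschitz in $x_1$. The log-likelihood ratio of the two laws in c) therefore has oscillation at most $C_\eps d_H(x_1,x_1')$, and c) follows from Hoeffding's lemma. In the version without spins, omit $b(\tau)$.
\end{proof}

\subsection{Decay Along Paths}
Consider a path with $j\ge1$ factors between two variables. Its \emph{transfer matrix} $M_j(s,s')$ is the weight of the path with end spins $s,s'$, summed over all other spins. It includes the $j$ weights $\psi$, the fields $\gamma$ of the inner variables, the messages entering the factors and inner variables from the side, and all noises of the $j$ factors except the two acting on the end spins. Changing an end spin affects only one weight $\psi$. So the entries of $M_j$ are within a factor $C$ of each other, uniformly in $j$ and $\eps$.

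For a positive matrix let
\[
\delta(M)=\max_{s,s',t,t'}\ln\frac{M(s,s')M(t,t')}{M(s,t')M(t,s')}.
\]
This quantity is invariant under transposition and under multiplication by positive diagonal matrices, and $d_H(Mx,Mx')\le\delta(M)$. By Birkhoff's theorem \cite{Bir}, $\tanh(\delta(\cdot)/4)$ is submultiplicative. Write $\E_\eps$ for the expectation over the tree process.

\begin{lemma}\label{lem:ks}
For every $\theta<1$ we have $(\theta D)^j\,\E_0[\delta(M_j)^2]\to0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Let $\eps=0$. We view a refinement $\Gamma$ as a channel with input $(x_e,\sigma_e)$, whose output $\xi$ is the posterior of $\sigma_e$ under the prior $x_e$. Let $\Gamma_0$ reveal nothing, and let $\Gamma_1$ reveal the spin.

The message $x_e$ is computed from the messages on $D$ edges further down. Apply $\Gamma$ on one of these edges and reveal the $D$ messages. This defines a refinement $L\Gamma$ of $x_e$. The map $L$ is affine and $L\Gamma_0=\Gamma_0$, so $L$ acts on the convex cone $\mathcal V=\{c(\Gamma-\Gamma_0):c\ge0\}$.

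Let $I(\Gamma^1,\dots,\Gamma^k)$ be the second expectation in $K_2$, with law $\Gamma^i$ for the $i$-th input. It is multilinear, and we put $Q(v,v')=I(v,v',\Gamma_0,\dots,\Gamma_0)$. Given the messages, $Z_\rf(\xi)/Z_\rf(x)$ is the density of the outputs in the tree process, with respect to their law under independent priors $x_i$. Hence $Q(\Gamma-\Gamma_0,\Gamma'-\Gamma_0)$ is the conditional mutual information, given the messages, of the outputs of $\Gamma$ and $\Gamma'$ on two edges of a factor. In particular $Q\ge0$ on $\mathcal V\times\mathcal V$.

Next, we show that $Q$ is positive semidefinite. Put $X=1-Z_\rf(\xi)$ and $X_0=1-Z_\rf(x)$. Then $Y_\rf\Lambda(Z_\rf(\xi)/Z_\rf(x))$ is a positive constant times
\[
(1-X_0)^{m-1}\Big(-X-(1-X)\ln(1-X_0)+\sum_{r\ge2}\frac{X^r}{r(r-1)}\Big).
\]
The terms that are affine in $X$ have an expectation that does not depend on the refinements. The power series of $(1-X_0)^{m-1}$ has non-negative coefficients. By \eqref{eq:pos}, each $\E[X^rX_0^l]$ is a finite sum of products $\prod_iP(\Gamma^i)$ with $P$ linear, and $P(\Gamma_0)\ge0$ if $k$ is odd. So $Q(v,v)$ is a non-negative combination of the terms $P(\Gamma_0)^{k-2}P(v)^2\ge0$.

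Now expand $K_2$ at $\Gamma_0+sv$ for $v\in\mathcal V$ and small $s>0$. By Observation~\ref{obs:markov}, inputs of $Z_\rv$ that belong to a single factor contribute exactly as in $I$. Since $d(k-1)=\kappa k$, the linear terms cancel. The mixed term of two inputs in different factors is again the conditional mutual information of their outputs, which is $Q(v,Lv)$. Hence the coefficient of $s^2$ is
\[
\Big(d\binom{k-1}{2}-\kappa\binom k2\Big)Q(v,v)+\binom d2(k-1)^2Q(v,Lv)=\frac{d(k-1)}2\big(DQ(v,Lv)-Q(v,v)\big).
\]
Stability gives $DQ(v,Lv)\le Q(v,v)$ on $\mathcal V$.

Let $v_0=\Gamma_1-\Gamma_0$ and $v=\sum_{j\le N}(\theta DL)^jv_0$. Then $\theta DLv-(v-v_0)\in\mathcal V$, so
\[
Q(v,v)-Q(v,v_0)\le\theta DQ(v,Lv)\le\theta Q(v,v).
\]
Together with $Q(v,v_0)^2\le Q(v,v)Q(v_0,v_0)$ this yields $Q(v,v_0)\le Q(v_0,v_0)/(1-\theta)$. As $N$ is arbitrary, $\sum_j(\theta D)^jQ(v_0,L^jv_0)<\infty$.

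Finally, $Q(v_0,L^jv_0)$ is the conditional mutual information of the end spins of a path with $j+1$ factors. Given the messages, these spins have a law proportional to $x(s)M_{j+1}(s,s')x'(s')$, all of whose entries are at least $c$. On such laws $\delta$ is Lipschitz, and it vanishes on product laws. Pinsker's inequality now gives $Q(v_0,L^jv_0)\ge c\,\E_0[\delta(M_{j+1})^2]$.
\end{proof}

\begin{lemma}\label{lem:open}
For every $\theta<1$ and all sufficiently small $\eps>0$ we have $\liminf_j(\theta D)^j\,\E_\eps[\delta(M_j)^2]=0$.
\end{lemma}
\begin{proof}
Let $|M|$ be the sum of the entries of $M$. For positive vectors $u,u'$, the number $\langle u,M_ju'\rangle$ is within a factor $C$ of $|u||M_j||u'|$. Hence, up to a factor $C$, the inputs of $M_j$ have the product law reweighted by $|M_j|^m$.

Cut a path with $\ell j$ factors into $\ell$ blocks. Then $M_{\ell j}=M^{(1)}E_1M^{(2)}\cdots E_{\ell-1}M^{(\ell)}$ with positive diagonal matrices $E_i$, and all these matrices are independent under the product law. Moreover, $|M_{\ell j}|$ is within a factor $C^\ell$ of $\prod_i|M^{(i)}|\prod_i|E_i|$. Since $\delta\le C$ on transfer matrices, Birkhoff's theorem gives $\delta(M_{\ell j})\le C^\ell\prod_i\delta(M^{(i)})$. Therefore
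\[
\E_\eps[\delta(M_{\ell j})^2]\le\big(C\,\E_\eps[\delta(M_j)^2]\big)^\ell,
\]
with $C$ independent of $j$, $\ell$ and $\eps$. By Lemma~\ref{lem:ks} there is $j$ with $C(\theta D)^j\E_0[\delta(M_j)^2]<1/2$. For this fixed $j$ we have $\E_\eps[\delta(M_j)^2]\to\E_0[\delta(M_j)^2]$, by weak convergence of the inputs and the exponential moments of the noise. So the inequality persists for small $\eps$, and we let $\ell\to\infty$.
\end{proof}

\subsection{The Boundary Forgets One Message}
Fix $\theta<1$ and $\eps>0$ as in Lemma~\ref{lem:open}. Retain each factor independently with probability $\theta$. Fix an edge $e$, call its variable the root, and consider the retained cluster on the root's side of $e$. Let $S$ be the part of this cluster up to and including the variables that are $R$ factors away from the root. The \emph{boundary factors} are the retained factors just below $S$, and the \emph{boundary edges} are their lower edges.

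Let $W$ consist of the shape of the cluster down to the boundary edges, the inputs of $S$ other than $y_e$, and the states of the boundary edges. In the version with spins, $W$ also contains the spins of $S$.

\begin{lemma}\label{lem:forget}
For every $\eps'>0$ there are $R$ and a random $W^*$ with the following properties, in both versions. Given the state of $e$, the law of $W^*$ does not depend on $y_e$. The joint laws of the state of $e$ with $W$ and with $W^*$ differ by at most $\eps'$ in total variation.
\end{lemma}
\begin{proof}
Let $W^*$ have the conditional law of $W$ with $y_e$ replaced by the uniform distribution. By Observation~\ref{obs:markov}, the inputs and spins of $S$ have the same conditional law in $W$ and in $W^*$. Fix them, and consider the upper edge $e'$ of a boundary factor. In its state only $x_{e'}$ depends on $y_e$. The two values of $x_{e'}$ have $d_H$-distance at most $\delta(M_R)$, where $M_R$ belongs to the path from the root to $e'$.

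Given the states of the edges $e'$, the boundary factors are independent. By Lemma~\ref{lem:kernel}c) and the chain rule, the expected relative entropy of $W$ with respect to $W^*$ is at most $C_\eps\,d\,(\theta D)^R\,\E_\eps[\delta(M_R)^2]$. Now apply Lemma~\ref{lem:open} and Pinsker's inequality.
\end{proof}

\section{The Relative Entropy of a Planted Model}\label{sec:planting}
In this section $A$ is an arbitrary finite set of states, and $o$ is a map on $A$ whose values we call \emph{types}. Let $p_\rv$ and $p_\rf$ be exchangeable laws on $A^d$ and $A^k$ with the same marginal $\rho>0$, such that $\Theta=p_\rf/\rho^{\otimes k}>0$. Let $p_\rf^o$ be the image of $p_\rf$ under $o$, and fix $\theta\in(0,1)$. Constants may depend on these data.

To generate the \emph{planted graph}, each variable $v\in[n]$ independently draws the states $\bm\zeta_v\sim p_\rv$ of its half-edges. Then, $N=\lfloor\theta dn/k\rfloor$ times, we draw a tuple from $p_\rf$ and attach a factor to uniformly random free half-edges with these states. If this is impossible we skip the step, which happens with exponentially small probability.

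The \emph{class} of a factor is its tuple of states, and its \emph{type} is its tuple of types. Given $\bm\zeta$ and the number of factors of each class, the planted graph $G$ is uniform. Now condition only on the types of the half-edges and on the number of factors of each type. Let $\cK_n$ be the expected relative entropy of $G$ with respect to the uniform law on the graphs with these data.

Let $H_n=H(\bm\zeta\mid o(\bm\zeta),G)$, and let $H_\rv=H(\bm\zeta_1\mid o(\bm\zeta_1))$. If $L_\zeta$ half-edges have state $\zeta$, of which $N_\zeta$ are used, and $N_b$ factors have class $b$, then there are $\prod_\zeta(L_\zeta)_{N_\zeta}/\prod_bN_b!$ graphs, where $(L)_N$ is the falling factorial. By Stirling's formula, the expected logarithm of this number is $\ln((dn)_{kN}/N!)-N\,\TC(p_\rf)+o(n)$. The same holds for types, with $p_\rf^o$. Conditioning on counts changes entropies by $O(\ln n)$, so
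\begin{equation}\label{eq:KH}
\cK_n=N\big(\TC(p_\rf)-\TC(p_\rf^o)\big)-nH_\rv+H_n+o(n).
\end{equation}

\subsection{Experiments}
An \emph{experiment} is a channel $\zeta\mapsto O$ whose output determines the type of $\zeta$. We identify it with the law of the posterior of $\zeta\sim\rho$ given $O$. Let $(\zeta_1,\dots,\zeta_d)\sim p_\rv$, and let $U\subseteq[d]$ contain each element independently with probability $\theta$. With independent pairs $(\zeta_{a,i},O_{a,i})$, where $\zeta_{a,i}\sim\rho$, define
\begin{align*}
I_\rv(O)&=\E\Big[\Lambda\Big(\E\Big[\prod_{a\in U}\Theta(\zeta_a,\zeta_{a,2},\dots,\zeta_{a,k})\,\Big|\,U,(o(\zeta_a))_{a\in[d]},(O_{a,i})_{a,i}\Big]\Big)\Big],\\
I_\rf(O)&=\E\big[\Lambda\big(\E[\Theta(\zeta_{1,1},\dots,\zeta_{1,k})\mid O_{1,1},\dots,O_{1,k}]\big)\big],\qquad \cK(O)=I_\rv(O)-\theta\kappa I_\rf(O).
\end{align*}
Consider the Markov chain on the tree defined by $p_\rv$ and $p_\rf$, and an edge $e$. Retain each of the other $d-1$ factors of its variable with probability $\theta$. Reveal which are retained, reveal the types of all $d$ edges of the variable, and apply $O$ independently to the lower edges of the retained factors. This is an experiment $\cR O$ about the state of $e$. We call $O$ \emph{stationary} if $\cR O=O$.

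\begin{proposition}\label{prop:ass}
We have
\[
\limsup_{n\to\infty}\frac{\cK_n}{n}\le\sup_{O\text{ stationary}}\cK(O)-\frac{\theta d}{k}\TC(p_\rf^o).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:ass}}
\head{Changing the Counts}
Fix the number of variables with each tuple of states and the number of factors of each class, close to their typical values. Take states and graph uniformly at random with these counts. We claim that increasing one factor count by one changes $H(\bm\zeta\mid o(\bm\zeta),G)$ by $O(1)$.

In the larger graph, mark a uniformly random factor of the class in question. The mark carries $O(1)$ information about $\bm\zeta$, because the class contains a positive fraction of all factors. Deleting the marked factor gives a sample of the smaller graph. Given that graph, the marked factor has entropy at most $k\ln(dn)$, and at least $k\ln(cn)$ if $\bm\zeta$ is also given. So it too carries $O(1)$ information, which proves the claim.

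Hence the conditional entropy is $H_n+o(n)$ in any model with the following properties. The variables have independent states with law $p_\rv$, the model is exchangeable in the variables, the graph is uniform given the states and class counts, and these counts are $Np_\rf+o(n)$ with high probability.

\head{The Coupling}
Fix $\theta_1\in(\theta,1)$. Take the planted graph on $n$ variables with parameter $\theta_1$, and give its factors independent uniform labels in $[0,1]$. Let $G_{j,t}$ consist of the factors that have label at most $t$ and only use variables in $[j]$. Put $t_j=(\theta/\theta_1)(n/j)^{k-1}$, and fix $u_0<u_1<1$ with $\theta u_0^{1-k}<\theta_1$. We consider $u_0n\le j\le u_1n$.

The graph $G_{j,t_j}$ has $\theta djp_\rf/k+o(n)$ factors in the various classes. So its conditional entropy is $H_j+o(n)$. The \emph{base graph} is $G_{j,t_{j+1}}$. We obtain $G_{j,t_j}$ from it by adding a batch of factors, and $G_{j+1,t_{j+1}}$ by adding the variable $j+1$ with its factors.

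\head{Pinning}
Let $L\to\infty$ slowly, let $\ell$ be uniform in $\{0,\dots,L-1\}$, and reveal the states of the first $\ell$ variables. This changes all conditional entropies by $o(n)$. Let $\tilde H_j$ be the resulting conditional entropy for $G_{j,t_j}$. Let $\cF_j$ be generated by the base graph, the types on $[j]$, the number $\ell$ and the pinned states.

Let $a_\ell$ be the conditional entropy of $\bm\zeta_{\ell+1}$ for a fixed value of $\ell$. By exchangeability $a_\ell$ is non-increasing, and the expected conditional total correlation of $r$ unpinned variables is $\sum_{i<r}(a_\ell-a_{\ell+i})$. Its average over $\ell$ is $O(r^2/L)$. A positive fraction of the half-edges is free. So, given $\cF_j$, the states of any fixed number of uniformly random free half-edges are independent, up to $o(1)$ in expected total variation.

Let $\Pi_j$ be the empirical law of the posteriors of the free half-edges. Its mean tends to $\rho$. Along any sequence $j=j(n)$ we may pass to a subsequence on which $\Pi_j$ converges in distribution to a random experiment $\bm O$.

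\head{The Increments}
Condition on $\cF_j$ and $\bm\zeta_1,\dots,\bm\zeta_j$. We first determine the conditional law of the new classes.

For the batch, each unused factor inside $[j]$ is added independently with probability $(t_j-t_{j+1})/(1-t_{j+1})$. So the batch converges to $\Po(\theta\kappa)$ factors with independent classes from $p_\rf$.

The variable $j+1$ is exchangeable with all variables outside $[j]$. So the conditional law of its states, its used half-edges and the classes of its factors is the conditional expectation of the empirical law of these data over $[n]\setminus[j]$. By the law of large numbers it converges in probability to the following law. The states have law $p_\rv$, each half-edge is used with probability $\theta$, and its factor has law $p_\rf$ conditioned on the state of that half-edge.

In both cases, by symmetry, the old half-edges used are uniform among the free half-edges with the required states. We compare with a reference procedure. It uses the limiting law for the number of new factors, or for the used half-edges of the new variable and their positions, and it chooses the old half-edges uniformly among all free ones.

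A fraction $\rho(\zeta)+o(1)$ of the free half-edges has state $\zeta$. So the density $Y$ of the new factors, given all states, is the product of $\Theta$ over these factors, up to $o(1)$ in probability. The probability of $r$ new factors is at most $C^r/r!$, and therefore $Y\le C^{r+1}$. We have excluded the events that some state has few free half-edges and that a factor contains the new variable twice. They have probability $O(1/n)$ and contribute $o(1)$ to the entropies.

The information that the new factors carry about the states is
\[
\E[\Lambda(Y)]-\E[\Lambda(\E[Y\mid\text{observed data}])],
\]
with expectations taken in the reference procedure. By pinning we may replace the joint posterior of the chosen half-edges by the product of their posteriors. So this information converges to $\theta\kappa(\TC(p_\rf)-\E[I_\rf(\bm O)])$ for the batch, and to $\theta d\,\TC(p_\rf)-\E[I_\rv(\bm O)]$ for the new variable. The new variable also adds entropy $H_\rv+o(1)$. Given $G_{j,t_j}$, the identity of the batch is independent of the states. Hence
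\begin{equation}\label{eq:increment}
\tilde H_{j+1}-\tilde H_j\to H_\rv-\frac{\theta d}{k}\TC(p_\rf)+\E[\cK(\bm O)].
\end{equation}

\head{Stationarity}
Let $\mu_e$ be the posteriors of the free half-edges after adding the variable $j+1$, and let $\Pi'$ be their empirical law. Up to $o(1)$, the likelihood of the new data is a function of the states of boundedly many random half-edges, and it is bounded above and below. By pinning and Bayes' rule, the posterior of a further random free half-edge changes by $o(1)$. So $\Pi'-\Pi_j\to0$ weakly, in probability.

For continuous functions $F$ and $f$, exchangeability of the unpinned variables gives
\[
\E\Big[F(\Pi')\sum_{e\text{ free at }j+1}f(\mu_e)\Big]=(1-\theta)d\,\E\Big[F(\Pi')\int f\,d\Pi'\Big]+o(1).
\]
The right hand side converges to $(1-\theta)d\,\E[F(\bm O)\int f\,d\bm O]$. By the description of the new data, pinning and Bayes' rule, the left hand side converges to $(1-\theta)d\,\E[F(\bm O)\int f\,d(\cR\bm O)]$. Since $F$ and $f$ are arbitrary, $\cR\bm O=\bm O$ almost surely.

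\head{Conclusion}
Let $b=H_\rv-\frac{\theta d}{k}\TC(p_\rf)+\sup\cK(O)$, with the supremum over stationary experiments. By \eqref{eq:increment} we have $\tilde H_{j+1}-\tilde H_j\le b+o(1)$, uniformly in $j$. Summing gives
\[
H_{\lfloor u_1n\rfloor}\le H_{\lceil u_0n\rceil}+(u_1-u_0)bn+o(n).
\]
Every large integer has the form $\lfloor u_1n\rfloor$. So the finite number $\lambda=\limsup_nH_n/n$ satisfies $u_1\lambda\le u_0\lambda+(u_1-u_0)b$, that is, $\lambda\le b$. Now \eqref{eq:KH} completes the proof.\qed

\section{Proof of Proposition \ref{prop:lower}}\label{sec:final}
Fix $\theta<1$ and $\eps>0$ as in Lemma~\ref{lem:open}. Let $\cC$ run through an increasing sequence of finite partitions of the space of pairs $\omega$ that generates the Borel sets. We discard cells of measure zero. Consider three planted graphs with parameter $\theta$.
\begin{itemize}
\item For $G^0$ there is a single state. So $G^0$ is uniform, and $\E[\ln Z(G^0)]=n\phi_n+O((1-\theta)n)+o(n)$.
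\item For $G^1$ the state of a half-edge is the cell of $\omega$, and there is a single type.
\item For $G^2$ the state is the cell of $\omega$ together with the spin, and the type is the cell.
\end{itemize}
The laws on tuples of states for $G^1$ and $G^2$ are the images of $p_\rv$ and $p_\rf$ from Section~\ref{sec:tree}, without and with spins. By Lemma~\ref{lem:kernel}b) they meet the assumptions of Section~\ref{sec:planting}. Let $\cK_n^i$ be the relative entropy $\cK_n$ for $G^i$.

\subsection{Comparing the Graphs}
\begin{lemma}\label{lem:transport}
For $i=1,2$ we have $|\E[\ln Z(G^i)]-\E[\ln Z(G^{i-1})]|\le C\sqrt{n\cK_n^i}+o(n)$, where $C$ does not depend on $\theta$, $\eps$ or $\cC$.
\end{lemma}
\begin{proof}
Fix the types of the half-edges and the number of factors of each type. A uniform graph with these data is obtained by filling at most $dn$ slots, one at a time, with uniformly random half-edges of the right types. Swapping two half-edges changes $\ln Z$ by at most $C$. By Azuma's inequality, $\ln Z$ is sub-Gaussian with variance proxy $Cn$. The entropy inequality and Jensen's inequality show that $\E[\ln Z(G^i)]$ is within $C\sqrt{n\cK^i_n}$ of the average of these uniform means.

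The types in $G^i$ have the law of the states in $G^{i-1}$, and $G^{i-1}$ is uniform given its states and class counts. The factor counts of the two models differ by $o(n)$ in expectation. Adding a factor changes the uniform mean by at most $C$, which proves the claim.
\end{proof}

\subsection{The Cost of Planting}
Define $K_1^{\eps,\theta}$ and $K_2^{\eps,\theta}$ like $K_1$ and $K_2$, with the following changes. The inputs have law $\pi_x$, the parameter is $m_\eps$, and each factor has a noisy weight $\psi_a$. In $K_1^{\eps,\theta}$ the noise is not observed. The coefficient $\kappa$ becomes $\theta\kappa$. Finally, in $Z_\rv$ the channel or refinement is only applied to the factors in a known random set $U\subseteq[d]$, which contains each factor with probability $\theta$. Let $\bar K_i^{\eps,\theta}\ge0$ be the supremum over all channels or refinements.

\begin{lemma}\label{lem:cost}
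For $i=1,2$ we have $\limsup_{\cC}\limsup_n\cK_n^i/n\le\bar K_i^{\eps,\theta}$.
\end{lemma}
\begin{proof}
The functional $\cK$ is also defined for the tree process itself. For $i=1$ we use the version without spins and a single type. For $i=2$ we use the version with spins, and the type is $\omega$.

If two laws of a pair $(\zeta,O)$ are close in total variation, then the posteriors of $\zeta$ are close on average. So, for kernels bounded by $C_\eps$, the functional $\cK$ is uniformly continuous in $p_\rv$ and in the law of $(\zeta,O)$ with respect to total variation, and in $\Theta$ with respect to $L^1(\rho^{\otimes k})$. Fix $\eps'>0$, and take $R$ from Lemma~\ref{lem:forget}.

\emph{Removing the partition.} The kernel $\Theta^\cC$ of the finite model is a conditional expectation of $\Theta$. So it has the same bounds and converges to $\Theta$ in $L^1$. For $i=1$ let $p_\rv^\cC=p_\rv$. For $i=2$ let $p_\rv^\cC$ be the law under which the $d$ pairs $\omega$ are distributed as in $p_\rv$, and the spin is drawn from its conditional law given their cells. By martingale convergence, $p_\rv^\cC\to p_\rv$ in total variation.

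On a finite subtree, draw the states of the variables independently from $p_\rv^\cC$, and reweight by the product of $\Theta^\cC$ over the factors. After passing to cells, this is the Markov chain of the finite model. As $\cC$ is refined, it converges in total variation to the tree process.

Let $O$ be stationary for the finite model, so that $\cK(O)=\cK(\cR^{R+1}O)$. The experiment $\cR^{R+1}O$ reveals the shape of the cluster, the types at the variables of $S$, and the outputs of $O$ on the boundary edges. We realize it on the chain just constructed. For $i=2$ we may also reveal the exact pairs $\omega$ at the variables of $S$, and at the central variable in $I_\rv$. This does not change $\cK$, because given the $d$ cells of a variable, its exact pairs are independent of everything else. We now pass to the tree process. This changes $\cK$ by an amount that tends to zero as $\cC$ is refined, uniformly in $O$.

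\emph{Removing one message.} For $i=1$, the observation is now obtained from $W$ by a channel. For $i=2$, Lemma~\ref{lem:kernel}a) shows that the pairs $\omega$ at $S$ and the inputs of $S$ determine each other. So the observation is equivalent to $\omega_e$ together with the output of a channel applied to $W$.

In both cases we replace $W$ by $W^*$, and call the output $O^*$. By Lemma~\ref{lem:forget} this changes $\cK$ by an amount that tends to zero with $\eps'$, uniformly in $O$. Given the state of $e$, the law of $O^*$ depends only on $x_e$ for $i=1$, and only on $(x_e,\sigma_e)$ for $i=2$.

\emph{Evaluation for $i=1$.} Let $P_0$ be the law of $O^*$ for $x\sim\pi_x$, let $P_1$ be its law for $\omega\sim\rho$, and put $r=\KL(P_1\|P_0)$. Consider the joint law of the $k$ outputs around a factor of the tree process. Its marginals are $P_1$, and its relative entropy with respect to $P_1^{\otimes k}$ is $I_\rf(O^*)$. Its density with respect to $P_0^{\otimes k}$ is $\E[Y_\rf\mid\text{observations}]$. So $I_\rf(O^*)$ is the second expectation in $K_1^{\eps,\theta}$ minus $kr$.

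In the same way, $I_\rv(O^*)$ is the first expectation minus $\theta d(k-1)r$. The terms with $r$ cancel, and $\cK(O^*)=K_1^{\eps,\theta}$ for the channel $O^*$.

\emph{Evaluation for $i=2$.} Let $P_0(\cdot\mid x)$ be the law of $O^*$ when the spin has prior $x$, and let $\xi$ be the corresponding posterior. Then $(x,\xi)$ is a refinement. Let $P_1(\cdot\mid\omega)$ be the law of $O^*$ given $\omega$ in the tree process, and put $r=\E_\eps[\KL(P_1(\cdot\mid\omega)\|P_0(\cdot\mid x))]$. Let $T$ be the total correlation of the pairs $\omega$ around a factor.

Given these pairs, the outputs around a factor have marginals $P_1(\cdot\mid\omega_l)$. Their density with respect to $\bigotimes_lP_0(\cdot\mid x_l)$ is $Z_\rf(\xi)/Z_\rf(x)$, computed with the noisy weight. By the chain rule, $I_\rf$ is the second expectation in $K_2^{\eps,\theta}$ plus $T-kr$.

Since the pairs $\omega$ form a Markov chain, the same argument shows that $I_\rv$ is the first expectation plus $\theta dT-\theta d(k-1)r$. Hence $\cK=K_2^{\eps,\theta}+\theta dT/k$. As $\cC$ is refined, $\TC(p_\rf^o)\to T$.

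In both cases the claim now follows from Proposition~\ref{prop:ass}, by letting $\eps'\to0$.
\end{proof}

\begin{observation}\label{obs:limit}
For $i=1,2$ we have $\bar K_i^{\eps,\theta}\to0$ as $\eps\to0$ and $\theta\to1$.
\end{observation}
\begin{proof}
We describe a channel by the law of the posterior of $x$, and a refinement by the law of $(x,\xi)$. Both range over compact spaces. Since $\pi_x\to\pi$, every limit point describes a channel or a refinement for $\pi$. The quantities $Z_\rv$ and $Z_\rf$ are continuous and bounded above and below, and the noise changes them by a factor that tends to one in every $L^p$. So along a convergent sequence $K_i^{\eps,\theta}$ tends to a value of $K_i$, which is at most zero by stability.
\end{proof}

\subsection{The Free Entropy of the Planted Graph}
In the tree process, let $b_\rv$ and $b_\rf$ be the conditional laws of the spins at a variable and at a factor, given the pairs $\omega$ around it. Let $\bm\sigma$ be the planted spins of $G^2$. The Gibbs variational principle gives
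\[
\E[\ln Z(G^2)]\ge\E\Big[\sum_v\ln\gamma(\bm\sigma_v)+\sum_{a\in G^2}\ln\psi(\bm\sigma_a)\Big]+H_n .
\]
We bound $H_n$ from below by \eqref{eq:KH} and $\cK_n^2\ge0$. As $\cC$ is refined, martingale convergence gives $H_\rv\to\E_\eps[H(b_\rv)]$ and $\TC(p_\rf)-\TC(p_\rf^o)\to\E_\eps[\TC(b_\rf)]$. Therefore
\[
\liminf_\cC\liminf_n\frac1n\E[\ln Z(G^2)]\ge F^{\eps,\theta}:=\E_\eps\big[\langle b_\rv,\ln\gamma\rangle+H(b_\rv)\big]+\frac{\theta d}{k}\,\E_\eps\big[\langle b_\rf,\ln\psi\rangle-\TC(b_\rf)\big].
\]
By weak convergence, $F^{\eps,\theta}\to F^{0,1}$ as $\eps\to0$ and $\theta\to1$.

We compute $F^{0,1}$. Without noise we have $b_\rv=\gamma\prod_a\hat x_a/Z_\rv$ and $b_\rf=\psi\prod_ix_i/Z_\rf$. The marginals of $b_\rf$ are $b_i=x_i\hat x_i/Z_\rf$, where $\hat x_i$ is formed from the other inputs. Hence
\begin{align*}
\langle b_\rv,\ln\gamma\rangle+H(b_\rv)&=\ln Z_\rv-\sum_{a=1}^d\langle b_\rv,\ln\hat x_a\rangle,\\
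\langle b_\rf,\ln\psi\rangle-\TC(b_\rf)&=\sum_{i=1}^k\langle b_i,\ln\hat x_i\rangle-(k-1)\ln Z_\rf .
\end{align*}
By Observation~\ref{obs:markov}, all terms $\langle b,\ln\hat x\rangle$ have the same expectation, so they cancel. This leaves
\[
F^{0,1}=\E[Y_\rv\ln Z_\rv]-\kappa\,\E[Y_\rf\ln Z_\rf]=B_m(\pi)+m\,\partial_mB_m(\pi)=\Phi_1 .
\]
The last equality holds because either $m=0$, or $m$ is an interior minimizer of $m\mapsto B_m(\pi)$.

Finally, Lemmas~\ref{lem:transport} and~\ref{lem:cost} give
\[
\liminf_{n\to\infty}\phi_n\ge F^{\eps,\theta}-C(1-\theta)-C\sqrt{\bar K_1^{\eps,\theta}}-C\sqrt{\bar K_2^{\eps,\theta}} .
\]
Let $\eps\to0$ and then $\theta\to1$. By Observation~\ref{obs:limit} the right hand side tends to $\Phi_1$. This proves Proposition~\ref{prop:lower}, and with it Theorems~\ref{thm:main} and~\ref{thm:stable}.\qed

\end{document}
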